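\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\area}{area}

\title{Two new commensurability classes of non-arithmetic lattices in $\PU(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two non-arithmetic lattices in $\PU(2,1)$ that are not commensurable with each other, nor with any lattice in the $23$ previously known non-arithmetic classes. The first comes from a rational sextic and a conic in $\PP^2$. The second comes from three rational curves in $\PP(1,1,4)$. Their orbifold Euler characteristics are $23/12$ and $5/6$. All computations can be checked by hand.
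\end{abstract}

\maketitle

\section{Introduction}

A central problem on complex hyperbolic lattices is to find the non-arithmetic ones. No general construction is known, and the list of examples is short.

The first examples in $\PU(2,1)$ are due to Mostow \cite{M80}. The hypergeometric groups of Deligne and Mostow \cite{DM,M86} give nine commensurability classes. Deraux, Parker and Paupert \cite{DPP1,DPP2} raised the number to $22$, using fundamental domains verified by computer. Their catalogue includes the two-dimensional non-arithmetic lattices that Couwenberg, Heckman and Looijenga \cite{CHL} attach to finite reflection groups. Two classes are known in $\PU(3,1)$ \cite{DM,D3}, and none in higher dimension. In October 2026, Yu \cite{Yu} showed that a mirror stabilizer in one of the three-dimensional examples gives a $23$rd class in $\PU(2,1)$. To my knowledge this is the best previous count.

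In \cite{D1,D2}, Deraux reconstructed several of the known lattices from the equality case of the orbifold Bogomolov--Miyaoka--Yau inequality, in the tradition of \cite{BHH}. We use this method to produce new lattices. The main point is to find the right configurations of curves.

We say that a curve has \emph{weight} $p$ in a divisor $\Delta$ if its coefficient is $1-1/p$.

\subsection*{The first surface}
Let $S\subset\PP^2$ be the image of the conic $u^2+v^2+w^2=0$ under
\begin{equation}\label{eq:phi}
\varphi(u:v:w)=(a:b:c)=\bigl(u^2v\;:\;uw(u+2v)\;:\;-(u^3+u^2v+v^3)\bigr).
\end{equation}
It is a rational sextic. The conic
\[
Q:\quad (a+b+c)^2+(a+b)^2+a^2=0
\]
has contact of order four with $S$ at two points. Let $X_1$ be the $(1,4)$-weighted blow-up that separates $S$ and $Q$ at these points (see \S\ref{sec:local}), with exceptional curves $E_1,E_2$. Primes denote strict transforms. Put
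\[
\Delta_1=\tfrac23S'+\tfrac34Q'+\tfrac23(E_1+E_2).
\]

\subsection*{The second surface}
In $\PP(1,1,4)$, with coordinates $(s:t:y)$, consider
\[
A:\ y^2=s^4t^3(4s-3t),\qquad B:\ 2y=s^4+4st^3-3t^4,\qquad F:\ 3t=4s.
\]
The curves $A$ and $B$ have contact of order four at $(1:1:1)$. Let $X_2$ be the $(1,4)$-weighted blow-up that separates them there, with exceptional curve $E$. Put
\[
\Delta_2=\tfrac23A'+\tfrac56B'+\tfrac56F'+\tfrac12E.
\]

\medskip
For a lattice $\Gamma\subset\PU(2,1)$, let $\chi(\Gamma)$ be the orbifold Euler characteristic of $\Gamma\backslash\BB^2$. Let $k(\Gamma)=\Q(\tr\Ad\gamma:\gamma\in\Gamma)$ be its adjoint trace field.

\begin{thm}\label{thm:A}
After removing one point from $X_1$ and three points from $X_2$, the pairs $(X_i,\Delta_i)$ are isomorphic as orbifolds to $\Gamma_i\backslash\BB^2$, where $\Gamma_1,\Gamma_2\subset\PU(2,1)$ are non-arithmetic lattices. Moreover:
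\begin{enumerate}
\item $\Gamma_1$ has one cusp, $\chi(\Gamma_1)=23/12$, and $\sqrt3\in k(\Gamma_1)$;
\item $\Gamma_2$ has three cusps, $\chi(\Gamma_2)=5/6$, and $\sqrt6\in k(\Gamma_2)$.
\end{enumerate}
\end{thm}

Commensurability is understood up to conjugation by holomorphic or antiholomorphic isometries.

\begin{thm}\label{thm:B}
The lattices $\Gamma_1$ and $\Gamma_2$ are not commensurable with each other, with any lattice in the $22$ classes of \cite{DPP2}, or with the lattice of \cite{Yu}. Hence $\PU(2,1)$ contains at least $25$ commensurability classes of non-arithmetic lattices.
\end{thm}

Unlike Yu's example, these lattices are not obtained from a previously known one. We do not decide whether there are infinitely many classes, or whether there are examples in dimension at least four. We also prove only the stated inclusions for the trace fields, which is all that Theorem~\ref{thm:B} needs.

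\subsection*{How the surfaces were found}
This paragraph is motivation and is not used in any proof. Deligne and Mostow use the cohomology of rank one local systems on a punctured sphere. I looked instead at twisted pull-backs of the rank two local system of a triangle group, along a Hurwitz family of branched covers. The first surface was suggested by covers of degree $10$ of the $(2,4,6)$ orbifold, with ramification $(2^5),(4^2,1^2),(6,1^4)$. The second was suggested by covers of degree $5$ of the $(2,3,4)$ orbifold, with ramification $(2,2,1),(3,1,1),(4,1)$. Here I was guided by the relation between algebraic solutions of Painlev\'e VI and triples of complex reflections \cite{Bo,LT}.

\section{Uniformization and local models}\label{sec:local}

We use the theorem of Kobayashi, Nakamura and Sakai \cite{KNS,Ko}, in the form stated in \cite[\S4.1]{D1}.

\begin{thm}\label{thm:KNS}
Let $X$ be a normal projective surface and let $\Delta=\sum(1-1/p_j)D_j$, with integers $p_j\ge2$. Suppose that $(X,\Delta)$ is log canonical and that $K_X+\Delta$ is ample. Let $X^0$ be the log terminal locus. Then $(X^0,\Delta)$ is an orbifold, and
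\[
(K_X+\Delta)^2\le 3\chi^{\rm orb}(X^0,\Delta).
\]
If equality holds, this orbifold is $\Gamma\backslash\BB^2$ for a lattice $\Gamma\subset\PU(2,1)$.
\end{thm}

Here $\chi^{\rm orb}=\sum_Z\chi(Z)/|G_Z|$, summed over strata $Z$ with constant local group $G_Z$. In the equality case, the points of $X\setminus X^0$ correspond to the ends of the quotient, that is, to the cusps of $\Gamma$.

We need two kinds of singularities of $\Delta$ at smooth points of the surface. In local coordinates $(\xi,\eta)$ they are:
\begin{itemize}
\item $T_k(p,q)$: two smooth branches $\eta=0$ and $\eta=\xi^k$, of weights $p$ and $q$;
\item $C(p)$: one branch $\eta^2=\xi^3$, of weight $p$.
\end{itemize}

\subsection*{Orbifold points}
The points $T_1(p,q)$, $C(3)$ and $T_2(3,3)$ are orbifold points, hence log terminal. Their local groups have orders $pq$, $24$ and $72$. The last two are the Shephard--Todd groups $G_4$ and $G_5$; see \cite[\S5.2.2]{D1}.

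Suppose next that the surface is locally $\C^2/\mu_k$, where $\mu_k$ acts diagonally and freely outside the origin. Suppose that $\Delta$ is the image of the axis $x=0$, with weight $p$. Lifting the action through $(x,y)\mapsto(x^p,y)$ gives an orbifold chart with an abelian local group of order $kp$.

\subsection*{Weighted blow-ups}
At a point of type $T_k(p,q)$, let $\pi:X'\to X$ be the blow-up with weights $(1,k)$ in $(\xi,\eta)$. Its two charts are
\[
(\xi,\eta)=(x,x^ky)\qquad\text{and}\qquad(\xi,\eta)=(xy,y^k).
\]
The second chart is taken modulo $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$ for $\zeta\in\mu_k$. The exceptional curve $E\cong\PP^1$ has $E^2=-1/k$. It contains one cyclic quotient point of order $k$, and it meets the two strict transforms transversally at distinct smooth points.

We have $K_{X'}=\pi^*K_X+kE$, and each branch pulls back to its strict transform plus $kE$. Thus, for any $\lambda\in\Q$,
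\begin{equation}\label{eq:disc}
K_{X'}+\Delta'+\lambda E=\pi^*(K_X+\Delta)+\Bigl(k\Bigl(\frac1p+\frac1q-1\Bigr)+\lambda\Bigr)E.
\end{equation}

\subsection*{Points at infinity}
If $1/p+1/q+1/k=1$, the last coefficient in \eqref{eq:disc} vanishes for $\lambda=1$. The pair $(X',\Delta'+E)$ is locally toric near $E$, with coefficients at most one, so it is log canonical there. Therefore $T_k(p,q)$ is log canonical but not log terminal. This applies to $T_3(3,3)$ and $T_2(3,6)$.

\section{The first ball quotient}

\begin{lem}\label{lem:S}
The map $\varphi$ is the normalization of a sextic $S$. The singularities of $S$ are six points of the form $\eta^2=\xi^3$, one node, and the point $(0:0:1)$, where two smooth branches have contact of order three.
\end{lem}

\begin{proof}
The three cubics in \eqref{eq:phi} have no common zero on the conic. The preimage of the line $a=0$ consists of the two points with $u=0$, which map to $(0:0:1)$, and the points $(1:0:\pm i)$, which map to $(0:\pm i:-1)$. At the latter points $a/c$ has a simple zero. So $(0:i:-1)$ has a single preimage, at which $\varphi$ is an immersion. Hence $\varphi$ is birational onto its image, and $S$ has degree six.

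Set $u=1$, so that $w^2=-1-v^2$. For $v\ne0$,
\[
\frac ba=w\Bigl(2+\frac1v\Bigr),\qquad \frac ca=-v^2-1-\frac1v,\qquad
d\Bigl(\frac ba,\frac ca\Bigr)=\frac{1-2v^3}{v^2}\,(1,w)\,\frac{dv}{w}.
\]
The form $dv/w$ is regular and nowhere zero on the affine conic. At each of the six points where $2v^3=1$, the factor $1-2v^3$ has a simple zero and $dw\neq0$. So the corresponding branch of $S$ has the form $\eta^2=\xi^3$.

The two points with $v=-1/2$ both map to $(1:0:3/4)$. Their tangent directions $(1,w)$ are distinct.

Near $u=0$, set $v=1$. Then $w=\pm i+O(u^2)$, and
\[
\frac ac=-u^2+O(u^4),\qquad \beta:=\frac bc=\mp i(2u+u^2)+O(u^3).
\]
Thus $4a/c-\beta^2=4u^3+O(u^4)$. The two branches are
\[
a/c=\beta^2/4\mp i\beta^3/8+O(\beta^4).
\]
They are smooth and have contact of order three.

The branches and intersections just found contribute $6+1+3=10$ to the total $\delta$-invariant of $S$. A rational sextic has total $\delta$-invariant exactly $10$. Any further singularity, or any coincidence among these eight points, would increase the total. So the list is complete.
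\end{proof}

\begin{lem}\label{lem:Q}
The smooth conic $Q$ meets $S$ at six points, all smooth on $S$. Two have contact of order four, and the other four are transverse.
\end{lem}

\begin{proof}
Substitute \eqref{eq:phi}, with $u=1$ and $w^2=-1-v^2$, into the equation of $Q$. The result is
\[
(v^6-8v^4-6v^3-8v^2-8v-1)-2w(2v^4+v^3-2v^2+v+1).
\]
This equals $f^2g$, where
\[
f=v+(1+v)w,\qquad g=1+2v-v^2+2w.
\]
Let a star denote the substitution $w\mapsto-w$. Then
\[
ff^*=(1+v+v^2)^2,\qquad gg^*=(v-1)^4+8(v-1)+12.
\]
Since $f+f^*=2v$, exactly one of $f,f^*$ vanishes at each point where $1+v+v^2=0$. There $v$ is a local coordinate. So $f$ has two double zeros. By the proof of Lemma~\ref{lem:S}, they map to smooth points of $S$.

The polynomial $x^4+8x+12$ is irreducible over $\Q$. Indeed, it has no real root, and modulo $5$ it is the product of $x+1$ and the irreducible cubic $x^3+4x^2+x+2$. Hence $gg^*$ has four simple roots, none of which is a root of
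\[
v,\quad 1+v^2,\quad 1+v+v^2,\quad 1+2v,\quad\text{or}\quad 1-2v^3.
\]
So $g$ has four simple zeros, which map to four further smooth points of $S$. These intersections have total multiplicity $2\cdot4+4=12=S\cdot Q$, so there are no others.
\end{proof}

By \S\ref{sec:local}, the pair $(X_1,\Delta_1)$ is log canonical. Its only point that is not log terminal is $(0:0:1)$, of type $T_3(3,3)$.

\subsection*{The log canonical class}
Let $H$ be the pull-back of the class of a line. We have
\[
-3+\tfrac23\cdot6+\tfrac34\cdot2=\tfrac52,\qquad 4\bigl(\tfrac13+\tfrac14-1\bigr)+\tfrac23=-1.
\]
So \eqref{eq:disc} gives
\[
L_1:=K_{X_1}+\Delta_1\equiv\tfrac52H-E_1-E_2,\qquad L_1^2=\frac{25}4-\frac14-\frac14=\frac{23}4.
\]
Since $Q'\equiv2H-4E_1-4E_2$, we also have $L_1\equiv2H+\frac14Q'$. Now $L_1\cdot E_j=1/4$ and $L_1\cdot Q'=3$. Every other irreducible curve $D$ satisfies $L_1\cdot D\ge2H\cdot D>0$. By the Nakai--Moishezon criterion, $L_1$ is ample.

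\subsection*{The Euler characteristic}
There are $18$ special points on $X_1$.
\[
\begin{array}{l|c|c}
\text{point}&\text{number}&\text{order of local group}\\\hline
C(3)\text{ on }S'&6&24\\
\text{node of }S'&1&9\\
S'\cap Q'&4&12\\
S'\cap E_j&2&9\\
Q'\cap E_j&2&12\\
\text{singular point of }X_1\text{ on }E_j&2&12\\
T_3(3,3)\text{ on }S'&1&\text{removed}
\end{array}
\]
Delete these points. Then $S'$ becomes a sphere with $6+2+4+2+2=16$ punctures, $Q'$ a sphere with $6$ punctures, and each $E_j$ a sphere with $3$ punctures. Their Euler characteristics are $-14,-4,-1,-1$. As $\chi(X_1)=5$, the open stratum has Euler characteristic $5-18+20=7$. Therefore
\[
\chi^{\rm orb}=7-\frac{14}3-\frac44-\frac23+\frac6{24}+\frac19+\frac4{12}+\frac29+\frac2{12}+\frac2{12}=\frac{23}{12}.
\]
Thus $L_1^2=3\chi^{\rm orb}$. Theorem~\ref{thm:KNS} gives a lattice $\Gamma_1$ with one cusp and $\chi(\Gamma_1)=23/12$.

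\section{The second ball quotient}

The plane $\PP(1,1,4)$ has one singular point, $o=(0:0:1)$, where it is the quotient of $\C^2$ by the scalar action of $\mu_4$. The curve $F$ passes through $o$ and is the image of a line in this chart. The curves $A$ and $B$ avoid $o$. Both $B$ and $F$ are smooth rational curves.

In the chart $s=1$, put $r(t)=t^3(4-3t)$. The curves become
\[
A:\ y^2=r(t),\qquad B:\ y=\frac{1+r(t)}2,\qquad F:\ t=\frac43.
\]
The curve $A$ is irreducible and rational, since $(y/t)^2=t(4-3t)$. Its only singular point in this chart is the origin, of type $C(3)$. It is simply tangent to $F$ at $(t,y)=(4/3,0)$, giving a point of type $T_2(3,6)$. The curves $B$ and $F$ cross transversally at $(4/3,1/2)$.

Along $B$, which is parametrized by $t$,
\[
y^2-r=\tfrac14(1-r)^2=\tfrac14(t-1)^4(3t^2+2t+1)^2.
\]
So $A\cap B$ consists of one point of type $T_4(3,6)$, which we blow up, and two points of type $T_2(3,6)$.

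It remains to examine $s=0$, in the chart $t=1$. There $A$ is given by $y^2=s^4(4s-3)$, so it has a point of type $T_2(3,3)$ at the origin. The curve $B$ meets $s=0$ at $y=-3/2$, away from $A$.

Hence $(X_2,\Delta_2)$ is log canonical. The points that are not log terminal are the three points of type $T_2(3,6)$.

\subsection*{The log canonical class}
Let $H$ be the pull-back of the degree one class, so $H^2=1/4$. The canonical class of $\PP(1,1,4)$ has degree $-6$, and $A,B,F$ have degrees $8,4,1$. We have
\[
-6+\tfrac23\cdot8+\tfrac56\cdot4+\tfrac56=\tfrac72,\qquad 4\bigl(\tfrac13+\tfrac16-1\bigr)+\tfrac12=-\tfrac32.
\]
So \eqref{eq:disc} gives
\[
L_2:=K_{X_2}+\Delta_2\equiv\tfrac72H-\tfrac32E,\qquad L_2^2=\frac{49}{16}-\frac9{16}=\frac52.
\]
Since $B'\equiv4H-4E$, we have $L_2\equiv2H+\frac38B'$. Also $L_2\cdot E=3/8$ and $L_2\cdot B'=2$. As before, $L_2$ is ample.

\subsection*{The Euler characteristic}
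There are $10$ special points on $X_2$.
\[
\begin{array}{l|c|c}
\text{point}&\text{number}&\text{order of local group}\\\hline
C(3)\text{ on }A'&1&24\\
T_2(3,3)\text{ on }A'&1&72\\
B'\cap F'&1&36\\
o&1&24\\
A'\cap E&1&6\\
B'\cap E&1&12\\
\text{singular point of }X_2\text{ on }E&1&8\\
T_2(3,6)&3&\text{removed}
\end{array}
\]
After deleting them, $A',B',F',E$ become spheres with $7,4,3,3$ punctures. Their Euler characteristics are $-5,-2,-1,-1$. As $\chi(X_2)=4$, the open stratum has Euler characteristic $4-10+9=3$. Therefore
\[
\chi^{\rm orb}=3-\frac53-\frac26-\frac16-\frac12+\frac1{24}+\frac1{72}+\frac1{36}+\frac1{24}+\frac16+\frac1{12}+\frac18=\frac56.
\]
Again $L_2^2=3\chi^{\rm orb}$. Theorem~\ref{thm:KNS} gives a lattice $\Gamma_2$ with three cusps and $\chi(\Gamma_2)=5/6$.

\begin{rk}
There is a separate check on both configurations. Each branch curve $D$ of a ball quotient is totally geodesic. So its normalization, with the induced orbifold structure, must satisfy $-\chi^{\rm orb}(D)=\frac23L_i\cdot D$. For $S',Q',E_j$, both sides equal $26/3$, $2$, $1/6$. For $A',B',F',E$, both sides equal $11/3$, $4/3$, $7/12$, $1/4$.
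\end{rk}

\section{Non-arithmeticity}

We use three standard facts; see \cite[\S4]{M80} and \cite[\S12]{DM}.
\begin{itemize}
\item The field $k(\Gamma)$ is a commensurability invariant.
\item If $g\in\mathrm U(2,1)$, then $\tr\Ad g=|\tr g|^2-1$.
\item A non-uniform arithmetic lattice in $\PU(2,1)$ has $k(\Gamma)=\Q$.
\end{itemize}
The last fact holds because an arithmetic lattice is defined over the totally real field $k(\Gamma)$, by a group that is compact at every other real place. Nontrivial unipotent elements rule out any such place.

To finish the proof of Theorem~\ref{thm:A}, it therefore suffices to show that $\sqrt3\in k(\Gamma_1)$ and $\sqrt6\in k(\Gamma_2)$. Put $\omega=e^{2\pi i/3}$.

\subsection*{The lattice $\Gamma_1$}
The local group at a point of $S'\cap Q'$ is generated by two commuting reflections of orders $3$ and $4$, with distinct mirrors. So $\Gamma_1$ contains an element represented by $\operatorname{diag}(\omega,i,1)$. Its adjoint trace is
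\[
|1+\omega+i|^2-1=1+\sqrt3.
\]

\subsection*{The lattice $\Gamma_2$}
The curve $E$ is the image of a complex geodesic $M\subset\BB^2$, the mirror of a reflection of order two. The three special local groups on $E$ are abelian, of orders $6,12,8$. Dividing by the order two subgroup that fixes $M$ pointwise gives cone points of orders $3,6,4$. Hence the stabilizer of $M$ acts on $M$ as the $(3,4,6)$ triangle group.

Choose a triangle for this group. Its vertices with angles $\pi/3$ and $\pi/6$ lie above $A'\cap E$ and $B'\cap E$. So $\Gamma_2$ contains reflections $R_1,R_2$ whose mirrors are orthogonal to $M$ at these vertices. Lift them to $\mathrm U(2,1)$ with eigenvalues $(1,1,e^{2\pi i/3})$ and $(1,1,e^{2\pi i/6})$.

Both lifts fix a vector polar to $M$. On its orthogonal complement they act as $e^{\pi i/3}g_1$ and $e^{\pi i/6}g_2$, where $g_1,g_2\in\mathrm{SU}(1,1)$ have traces $1$ and $\sqrt3$. Let $\ell$ be the distance between the two vertices, in curvature $-1$. The hyperbolic law of cosines gives
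\[
\tr(g_1g_2)=2\Bigl(\cos\frac\pi3\cos\frac\pi6-\sin\frac\pi3\sin\frac\pi6\cosh\ell\Bigr)=-2\cos\frac\pi4=-\sqrt2.
\]
Therefore $\tr(g_1g_2^{-1})=\tr g_1\tr g_2-\tr(g_1g_2)=\sqrt3+\sqrt2$, and
\[
\tr\Ad(R_1R_2^{-1})=\bigl|1+e^{\pi i/6}(\sqrt3+\sqrt2)\bigr|^2-1=8+3\sqrt6.
\]
This proves Theorem~\ref{thm:A}.\qed

\section{Cusps in finite covers}

Bounding the index of an inclusion of lattices by cusp volumes is the method of \cite[\S7.2.2]{DPP2}, also used in \cite{Yu}. We express it as an identity involving a sum of squares, which lets us combine the bound with congruence arguments.

Use the Hermitian form $\langle z,z'\rangle=z_1\bar z'_3+z_2\bar z'_2+z_3\bar z'_1$. In the chart $z_3=1$, the ball is the domain
\[
h:=-2\operatorname{Re}z_1-|z_2|^2>0.
\]
Put a cusp of a lattice at the null vector $p=(1,0,0)$. Its stabilizer $P$ preserves $h$. It acts on the $z_2$-plane through a discrete cocompact group $W$ of orientation preserving Euclidean isometries. The kernel of this action is the center of $P$. It is generated by a vertical translation $V:z_1\mapsto z_1+i\tau$, with $\tau>0$. Define the \emph{Euler number} of the cusp by
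\[
e(P)=\frac{2\area(\C/W)}{\tau}.
\]

Let $W_0\subset W$ be a translation subgroup of finite index. A lift of the translation by $\nu$ has the form
\[
(z_1,z_2)\mapsto(z_1-\bar\nu z_2+\mathrm{const},\ z_2+\nu).
\]
So lifts of a basis of $W_0$ have commutator $V^{\pm n}$, where $n\tau=2\area(\C/W_0)$. Consequently
\begin{equation}\label{eq:euler}
e(P)=\frac{n}{[W:W_0]}.
\end{equation}
This shows that $e(P)$ depends only on the abstract group $P$. The full translation subgroup has index $1,2,3,4$ or $6$ in $W$, so $12e(P)$ is a positive integer.

\begin{lem}\label{lem:e}
Cusps given by points of type $T_3(3,3)$, $T_2(3,6)$ and $C(6)$ have Euler numbers $1/3$, $1/2$ and $1/6$, respectively.
\end{lem}

\begin{proof}
The cusp group is the orbifold fundamental group of the end, hence of the link of the point. The local model is invariant under a circle action with weights $(1,3)$, $(1,2)$ or $(2,3)$, respectively. This makes the link a Seifert fibered orbifold over a Euclidean orbifold of type $(3,3,3)$, $(2,3,6)$ or $(2,3,6)$. For weights $(\alpha,\beta)$, the Euler number of the fibration is $-1/(\alpha\beta)$, the self-intersection of the exceptional curve of the weighted blow-up.

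The general fiber generates the center of the fundamental group. Pull back to a torus covering the base with degree $N$. We obtain a circle bundle of Euler number $-N/(\alpha\beta)$. So $n=N/(\alpha\beta)$ in \eqref{eq:euler}, and $e=1/(\alpha\beta)$.
\end{proof}

The next bound is a standard consequence of Shimizu's lemma; see \cite{Pa}. We include a proof to fix the constant.

\begin{lem}\label{lem:shimizu}
If a lattice $\Lambda$ has a cusp of Euler number $\varepsilon$, then
\[
\frac{\varepsilon}{\chi(\Lambda)}\le\frac{16\pi^2}3<53.
\]
\end{lem}

\begin{proof}
We keep the notation above. On vectors,
\[
Vz=z+i\tau\langle z,p\rangle p,\qquad h(z)=-\frac{\langle z,z\rangle}{|\langle z,p\rangle|^2}.
\]
We first show that the horoball $U=\{h>2\tau\}$ is disjoint from $gU$ for every $g\in\Lambda\setminus P$.

Lift $g$ to $\mathrm U(2,1)$, and put $q=gp$ and $\kappa=\langle q,p\rangle\ne0$. The elements $V$ and $gVg^{-1}$ act trivially on the orthogonal complement of $\C p+\C q$. On $\C p+\C q$ they act by
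\[
\begin{pmatrix}1&i\tau\kappa\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\i\tau\bar\kappa&1\end{pmatrix}.
\]
These matrices generate a discrete subgroup of $\mathrm{SL}_2(\C)$. The classical Shimizu lemma gives $\tau|\kappa|\ge1$.

Suppose that $z$ represents a point of $U\cap gU$, with $\langle z,z\rangle=-1$. Then $|\langle z,p\rangle|^2$ and $|\langle z,q\rangle|^2$ are both less than $1/(2\tau)$. Let $z'$ be the orthogonal projection of $z$ to $\C p+\C q$. The orthogonal complement of this plane is positive, so
\[
1\le|\langle z',z'\rangle|\le\frac{2|\langle z,p\rangle|\,|\langle z,q\rangle|}{|\kappa|}<\frac1{\tau|\kappa|}\le1.
\]
This is a contradiction. Thus $P\backslash U$ embeds in $\Lambda\backslash\BB^2$.

Let $\Omega=-\frac{i}{2\pi}\partial\bar\partial\log h$. The Chern forms of the ball are $c_1=-3\Omega$ and $c_2=3\Omega^2$. The Gauss--Bonnet formula for finite volume quotients \cite{CG} gives $\chi(\Lambda)=3\int_{\Lambda\backslash\BB^2}\Omega^2$. As a measure,
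\[
\Omega^2=\pi^{-2}h^{-3}\,dh\;d(\operatorname{Im}z_1)\;d\area(z_2).
\]
Hence
\[
\chi(\Lambda)\ge3\int_{P\backslash U}\Omega^2=\frac{3\tau\area(\C/W)}{2\pi^2(2\tau)^2}=\frac{3\varepsilon}{16\pi^2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:squares}
Let $\Gamma\subset\Lambda$ be lattices, with index $d$. Fix a cusp of $\Lambda$, of Euler number $\varepsilon$. Let $e_1,\dots,e_r$ be the Euler numbers of the cusps of $\Gamma$ above it. Then there are positive integers $m_1,\dots,m_r$ such that
\begin{equation}\label{eq:sq1}
d\,\varepsilon=\sum_je_jm_j^2.
\end{equation}
Consequently
\begin{equation}\label{eq:sq2}
\frac{\sum_je_jm_j^2}{\chi(\Gamma)}=\frac{\varepsilon}{\chi(\Lambda)}<53.
\end{equation}
\end{prop}

\begin{proof}
Let $P$ be the cusp group in $\Lambda$. The cusps above it correspond to the double cosets $\Gamma g_jP$. Their groups are conjugate to $P_j=P\cap g_j^{-1}\Gamma g_j$, and $d=\sum_j[P:P_j]$.

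Let $V^{m_j}$, with $m_j>0$, generate the vertical translations in $P_j$. Let $l_j$ be the index of the image of $P_j$ in $W$. Then $[P:P_j]=l_jm_j$, and the definition of the Euler number gives $e_j=\varepsilon l_j/m_j$. So $\varepsilon[P:P_j]=e_jm_j^2$, and summing gives \eqref{eq:sq1}. Finally, \eqref{eq:sq2} follows from $\chi(\Gamma)=d\chi(\Lambda)$ and Lemma~\ref{lem:shimizu}.
\end{proof}

\section{The classes are new}

We now prove Theorem~\ref{thm:B}. Twelve of the $23$ known classes are cocompact, so they contain neither $\Gamma_1$ nor $\Gamma_2$. The other eleven are represented in the following table. The notation and data are from \cite[\S7 and Appendix~A]{DPP2} and, for $\Lambda_{29}$, from \cite[Theorem~1.1]{Yu}.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|c}
\text{lattice}&k&\chi\\\hline
\Sc(3,\sigma_1)&\Q(\sqrt6)&2/9\\
\Sc(4,\sigma_1)&\Q(\sqrt2)&7/16\\
\Sc(6,\sigma_1)&\Q(\sqrt6)&43/72\\
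\Sc(4,\bar\sigma_4)&\Q(\sqrt7)&25/224\\
\Sc(6,\bar\sigma_4)&\Q(\sqrt{21})&25/126\\
\Sc(3,\sigma_5)&\Q(\sqrt5)&49/180
\end{array}
\qquad
\begin{array}{l|l|c}
\text{lattice}&k&\chi\\\hline
\Sc(4,\sigma_5)&\Q(\sqrt3,\sqrt5)&17/36\\
\Tc(4,\mathbf S_2)&\Q(\sqrt3,\sqrt5)&1/3\\
\Tc(4,\mathbf E_2)&\Q(\sqrt3)&17/32\\
\Gamma(6,1/6)&\Q(\sqrt3)&11/144\\
\Lambda_{29}&\Q(\sqrt3)&43/72\\
\multicolumn{3}{c}{}
\end{array}
\]

We also use Deraux's description of two of these quotients \cite[\S\S1, 4 and 5]{D2}. The lattice $\Sc(3,\sigma_1)$ has one cusp, of type $T_3(3,3)$. The lattice $\Sc(6,\sigma_1)$ has two cusps, both of type $C(6)$.

By Margulis's commensurator theorem \cite[Chapter~IX]{Ma}, a non-arithmetic lattice has finite index in its commensurator. That commensurator is therefore a lattice, and it contains a conjugate of every lattice in the class.

\begin{prop}\label{prop:23}
If $\Gamma$ is commensurable with $\Gamma_1$, then the numerator of $\chi(\Gamma)$, in lowest terms, is divisible by $23$.
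\end{prop}

\begin{proof}
Let $\Lambda$ be the commensurator of $\Gamma_1$, and let $d=[\Lambda:\Gamma_1]$. The only cusp of $\Gamma_1$ has Euler number $1/3$. Proposition~\ref{prop:squares} gives a positive integer $m$ with
\[
d\cdot12\varepsilon=4m^2,\qquad m^2<3\cdot53\cdot\frac{23}{12}<18^2.
\]
Since $12\varepsilon$ is an integer and $m\le17$, the prime $23$ does not divide $d$. The number $\chi(\Gamma)$ is an integer multiple of $\chi(\Lambda)=23/(12d)$, which proves the claim.
\end{proof}

No numerator in the table is divisible by $23$, and $\chi(\Gamma_2)=5/6$. So $\Gamma_1$ lies in none of the known classes, and it is not commensurable with $\Gamma_2$.

Since $\sqrt6\in k(\Gamma_2)$, the only known classes that could contain $\Gamma_2$ are those of $\Sc(3,\sigma_1)$ and $\Sc(6,\sigma_1)$. We exclude them in turn. In each case, suppose that a lattice $\Lambda$ contains both $\Gamma_2$ and a conjugate of the group in question.

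\subsection*{The class of $\Sc(3,\sigma_1)$}
This group has one cusp, so $\Lambda$ has one cusp. Apply \eqref{eq:sq2} to both subgroups. The three cusps of $\Gamma_2$ have Euler number $1/2$. We obtain positive integers $m,m_1,m_2,m_3$ with
\[
\frac{m^2/3}{2/9}=\frac{(m_1^2+m_2^2+m_3^2)/2}{5/6}<53.
\]
Thus $m\le5$ and
\[
2(m_1^2+m_2^2+m_3^2)=5m^2.
\]
So $m$ is $2$ or $4$, and $m_1^2+m_2^2+m_3^2$ is $10$ or $40$. But $10$ is not a sum of three positive squares. Neither is $40$: reducing modulo $4$ shows that all three would be even, which leads back to $10$. This is a contradiction.

\subsection*{The class of $\Sc(6,\sigma_1)$}
Let $d$ and $d'$ be the indices in $\Lambda$ of this group and of $\Gamma_2$. Comparing Euler characteristics gives $43d'=60d$. So $43$ divides $d$.

Fix a cusp of $\Lambda$. One or two cusps of $\Sc(6,\sigma_1)$ lie above it, each of Euler number $1/6$. By Proposition~\ref{prop:squares}, there are integers $m_1\ge1$ and $m_2\ge0$ with
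\[
d\cdot12\varepsilon=2(m_1^2+m_2^2),\qquad m_1^2+m_2^2<6\cdot53\cdot\frac{43}{72}<190.
\]
Hence $43$ divides $m_1^2+m_2^2$. As $43\equiv3\pmod4$, it divides $m_1$. This contradicts $1\le m_1^2<190$.

So $\Gamma_2$ lies in none of the known classes. This proves Theorem~\ref{thm:B}.\qed

\end{document}
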